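\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\LL}{\mathcal L}
\newcommand{\EE}{\mathcal E}
\newcommand{\VV}{\mathcal V}
\newcommand{\DD}{\mathcal D}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Toda chain between two heat baths: effective equation and ballistic transport}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For the Toda chain
$$
\dot r_i=p_{i+1}-p_i,\qquad \dot p_i=e^{-r_{i-1}}-e^{-r_i}
$$
of $N$ particles, kept under a constant pressure and coupled at its ends to heat baths with temperatures $T_L>T_R$, we prove that there is a unique steady state, and that its heat flux lies between two positive constants independent of $N$. This holds for any strength $\nu$ of the coupling, both for Langevin baths and for baths acting through Brownian pistons. The piston model is a damped-driven integrable system with only two sources of noise. We show that as $\nu\to0$ its actions converge in distribution to those of an {\it effective equation}, which is elliptic and well posed. It follows that the steady state converges to the Gibbs measure with the temperature $\frac12(T_L+T_R)$.
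\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is heat conduction in the Toda chain. The chain has $N\ge3$ particles with momenta $p_1,\dots,p_N$. The spring to the right of the $i$-th particle has the stretch $r_i$ and exerts the force $F_i=e^{-r_i}$. Away from the ends
\begin{equation}\label{toda}
\dot r_i=p_{i+1}-p_i,\qquad \dot p_i=F_{i-1}-F_i .
\end{equation}
The chain is compressed by a constant force $P>0$, and its ends touch heat baths with temperatures $T_L\ge T_R>0$. We consider two kinds of contact. In both, $\nu>0$ is the coupling and $\beta_L,\beta_R$ are independent Wiener processes.

In the {\it Langevin model} the springs are labelled by $\Lambda=\{1,\dots,N-1\}$, we set $F_0=F_N=P$, and
\begin{equation}\label{lang}
\begin{split}
dp_1&=(P-F_1-\nu p_1)\,dt+\sqrt{2\nu T_L}\,d\beta_L,\\
dp_N&=(F_{N-1}-P-\nu p_N)\,dt+\sqrt{2\nu T_R}\,d\beta_R .
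\end{split}
\end{equation}
In the {\it piston model} $\Lambda=\{0,\dots,N\}$. The two outer springs are attached to massless pistons of mobility $\nu$, immersed in the baths:
\begin{equation}\label{pist}
\begin{split}
dr_0&=\big(p_1+\nu(F_0-P)\big)\,dt+\sqrt{2\nu T_L}\,d\beta_L,\\
dr_N&=\big(-p_N+\nu(F_N-P)\big)\,dt+\sqrt{2\nu T_R}\,d\beta_R .
\end{split}
\end{equation}
All other variables obey \eqref{toda}. Write $z=(p,r)$, and introduce the length and the enthalpy
$$
\ell=\sum_{i\in\Lambda}r_i,\qquad H=\tfrac12\sum_{i=1}^N p_i^2+\sum_{i\in\Lambda}F_i+P\ell+{\rm const},
$$
where the constant makes $H\ge1$. In both models the generator is
$$
\LL=A+\nu S,\qquad S=S_L+S_R,\qquad S_\alpha=T_\alpha\p_\alpha^2-(\p_\alpha H)\p_\alpha .
$$
Here $A$ is the vector field obtained for $\nu=0$. The pair $(\p_L,\p_R)$ is $(\p_{p_1},\p_{p_N})$ for \eqref{lang} and $(\p_{r_0},\p_{r_N})$ for \eqref{pist}. The heat flux in a steady state $\mu$ is the mean power supplied by the left bath,
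$$
J=\nu\,\mu(S_LH)=-\nu\,\mu(S_RH).
$$

A basic problem of non-equilibrium statistical mechanics is to find how $J$ depends on $N$, see \cite{BLR}. Fourier's law predicts $J\sim N^{-1}$. For the harmonic chain the steady state is an explicit Gaussian measure and $J$ does not decay with $N$, i.e.\ the transport is {\it ballistic} \cite{RLL}. The Toda chain is integrable, and it has long been expected to be ballistic too. The evidence is numerical, or comes from Mazur's inequality for the isolated chain; see \cite{LLP,Z,SY}. To my knowledge this has not been proved for the chain driven by baths, nor for any other chain with a smooth anharmonic interaction and Hamiltonian bulk. Even the existence of a steady state does not follow from the known theorems \cite{EPR,RBT,CEHR}. They deal with potentials of polynomial type, while $e^{-r}+Pr$ is exponential on one side and linear on the other.
\smallskip

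\noindent{\bf Theorem A.} {\it Each of the two models has a unique stationary measure $\mu=\mu_{N,\nu}$. It has a smooth density, and $\mu(H^n)\le C(n,N,\nu_0)$ for all $n$ and all $\nu\le\nu_0$.}
\smallskip

To see what this measure looks like, take the piston model with small $\nu$. For $\nu=0$ it is the Toda chain with fixed ends. This system has global Birkhoff coordinates $w=(v,\ell)\in\mathbb C^N\times\R$, in which the motion is a rotation of each $v_k$, and the actions are $I_k=\frac12|v_k|^2$. For $\nu>0$ the vector $(I,\ell)$ moves in the slow time $\tau=\nu t$. Its formally averaged equation lives in $\R_+^N\times\R$, and the dispersion has square-root singularities at the boundary.

Kuksin \cite{K} met the same obstacle for the damped-driven KdV equation. He removed it by averaging the perturbation over the rotations of the Cartesian variables $v$, with a separate noise for each rotation. The result is a regular {\it effective equation}, whose actions solve the singular one. We carry this construction over to the chain in Section~\ref{s_eff}.

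The averaging theorems of \cite{FW,KP,K,HKP} assume a non-degenerate noise, which keeps solutions away from resonances. In \cite{K} it is also needed to lift solutions of the averaged equation. Here two Wiener processes drive $2N+1$ variables. We replace the non-degeneracy by a rank condition along unperturbed trajectories. This condition excludes resonances, and it also makes the effective equation elliptic. (See \cite{BL} for another approach to small degenerate noise, by estimates of densities, and \cite{SW} for a recent effective diffusion in a different setting.)
\smallskip

\noindent{\bf Theorem B.} {\it Consider the piston model with a fixed $N$, and let $\nu\to0$.

i) For any initial point, the process $(I,\ell)(z(\tau/\nu))$, $\tau\ge0$, converges in distribution to $(I,\ell)(w(\tau))$. Here $w$ solves the effective equation \eqref{eff} with the same initial point.

ii) The measure $\mu_{N,\nu}$ converges weakly to the Gibbs measure $Z^{-1}e^{-H/\bar T}dz$, where $\bar T=\frac12(T_L+T_R)$.}
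\smallskip

By Theorem~A the moments converge as well. So in the limit the temperature profile is flat, $\mu(p_i^2)\to\bar T$, and $J/\nu\to\frac12P(T_L-T_R)$.

The reason for ii) is that the effective equation cannot tell the left bath from the right one. In particular, $F_0^2-F_N^2$ has zero average on each invariant torus. The corresponding homological equation $AQ=F_0^2-F_N^2$ has a polynomial solution whose derivatives $\p_LQ,\p_RQ$ do not depend on $N$. With this solution in hand we can drop the assumption that $\nu$ is small, and also treat the Langevin model.
\smallskip

\noindent{\bf Theorem C.} {\it In both models, for every $\nu>0$ there are $c,C>0$, independent of $N$, such that
$$
c\,(T_L-T_R)\le J\le C\,(T_L-T_R).
$$
In the piston model, for $\nu\le1$ and with $C'$ independent of $N$ and $\nu$,
$$
\big|J-\tfrac12\nu P(T_L-T_R)\big|\le C'\nu^2(T_L-T_R).
$$}

Theorem~B is proved in Section~\ref{s_av} and Theorem~C in Section~\ref{s_flux}. The second proof does not rely on the first. The function $Q$ is the cubic Toda integral. It was used for the isolated chain in \cite{Z}, and quantities conserved up to boundary terms were used for quantum spin chains in \cite{Pr}.

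We do not prove that $J$ has a limit as $N\to\infty$, and we do not treat Langevin baths combined with immobile walls.

\medskip
\noindent{\it Agreements.} Constants may depend on $P,T_L,T_R$, locally uniformly. Outside Section~\ref{s_flux} they may also depend on $N$.

\noindent{\it Notations.} We write $m(g)=\int g\,dm$. The index $\alpha$ takes the values $L,R$. The Haar measure on $\T^N$ is $d\theta$, and $\phi^t$ is the flow of $A$.

\section{Preliminaries}

\subsection{Balance relations}

Put $p_0=p_{N+1}=0$ in the piston model, and $p_0=p_1$, $p_{N+1}=p_N$ in the Langevin model. Then in both cases $AF_i=F_i(p_i-p_{i+1})$ for $0\le i\le N$. The field $A$ is divergence-free and $AH=0$. Set
$$
j_i=F_i^2+F_ip_ip_{i+1},\qquad d_i=\tfrac13p_i^3+p_i(F_{i-1}+F_i).
$$
A direct calculation gives, for $1\le i\le N$,
\begin{equation}\label{bal}
\begin{split}
A(p_iF_i)&=F_i(p_i^2+F_{i-1})-j_i,\\
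A(p_iF_{i-1})&=j_{i-1}-F_{i-1}(p_i^2+F_i),\\
Ad_i&=j_{i-1}-j_i .
\end{split}
\end{equation}
Hence
\begin{equation}\label{hom}
AQ=j_0-j_N,\qquad Q=\sum_{i=1}^Nd_i .
\end{equation}
Note that $j_0=F_0^2$ in the piston model and $j_0=P^2+Pp_1^2$ in the Langevin model, and similarly for $j_N$.

We also need the quartic function
$$
\tfrac14\sum_{i=1}^Np_i^4+\sum_{i\in\Lambda}\Big(F_i(p_i^2+p_ip_{i+1}+p_{i+1}^2)+\tfrac12F_i^2\Big)+\sum_{i,\,i+1\in\Lambda}F_iF_{i+1}.
$$
In the Langevin model we call it $Q_4$. It is a quarter of the trace of the fourth power of the Lax matrix of the free chain, so $AQ_4=P(\p_L-\p_R)Q_4$. In the piston model $Q_4$ is this function plus $\frac12(F_0^2+F_N^2)$. It is then half of the corresponding integral of the ring of $2N+2$ particles, restricted to the odd configurations $p_{-i}=-p_i$, $F_{-i-1}=F_i$. So $AQ_4=0$.

\subsection{The steady state}

Let $Y$ be the vector field $\p_L$, and let $Y_t(z)=d\phi^{-t}\,Y(\phi^tz)$.

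\begin{lemma}\label{l_rank}
At every point the vectors ${\rm ad}_A^kY$, $k\ge0$, span the phase space. Hence so do the vectors $Y_t$, $t\in\R$. The first assertion remains true if $A$ is replaced by the full drift of $\LL$.
\end{lemma}

\begin{proof}
Number the coordinates $\zeta_0,\zeta_1,\dots$ along the chain, with stretches and momenta alternating, so that $Y=\p_{\zeta_0}$. The $k$-th component of the drift depends only on $\zeta_{k-1},\zeta_k,\zeta_{k+1}$. Its derivative in $\zeta_{k-1}$ is $-1$ or $-F_i$, so it never vanishes. By induction, ${\rm ad}_A^kY$ is a combination of $\p_{\zeta_0},\dots,\p_{\zeta_k}$ whose last coefficient is non-zero. These brackets are the $t$-derivatives of $Y_t$ at $t=0$.
\end{proof}

\begin{proposition}\label{p_lyap}
Let $\nu\le\nu_0$. For each $n\ge1$ there is a smooth function $\VV_n\ge1$ such that $\LL\VV_n\le\nu(C_n-c_nH^{2n-1})$, where $c_n,C_n>0$ do not depend on $\nu$.
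\end{proposition}

The proof is in Appendix~\ref{a_lyap}.

\begin{proof}[Proof of Theorem A]
The function $H$ has compact sublevel sets and $SH\le C$, so solutions are global. Proposition~\ref{p_lyap} and the Bogolyubov--Krylov argument give a stationary measure with the stated moments. By Lemma~\ref{l_rank} and H\"ormander's theorem, stationary measures have smooth densities and the process is strong Feller. So distinct ergodic stationary measures have disjoint supports.

Without the noise, $\dot H=-\nu\sum_\alpha(\p_\alpha H)^2$. Suppose $\p_LH$ vanishes along a trajectory. Going along the chain, we find that all $p_i=0$ and all $F_i=P$. By LaSalle's principle every noiseless trajectory therefore tends to this point. By the support theorem the point lies in the support of every stationary measure, and uniqueness follows.
\end{proof}

By It\^o's formula and Theorem~A,
\begin{equation}\label{stat}
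\mu(\LL g)=0
\end{equation}
whenever $g$ and its first two derivatives are bounded by a power of $H$.

\subsection{Birkhoff coordinates}

From here to the end of Section~\ref{s_av} we consider the piston model. The flow $\phi^t$ preserves $\ell$. On each leaf $\{\ell={\rm const}\}$ it is Hamiltonian, with the canonical variables $x_i=r_0+\dots+r_{i-1}$ and $p_i$.

\begin{theorem}[\cite{H}, based on \cite{HK}]\label{t_birk}
There is a real-analytic symplectic diffeomorphism $\Psi_0$ from the leaf $\{\ell=0\}$ onto $\mathbb C^N$, which transforms the Toda Hamiltonian with fixed ends to a function $h_0(I)$ of the actions $I_k=\frac12|v_k|^2$. This function is real-analytic on $[0,\infty)^N$, and its Hessian at $I=0$ is non-degenerate.
\end{theorem}

The other leaves reduce to this one by scaling. Put $s=e^{-\ell/(2N+2)}$ and
$$
\Psi(z)=(v,\ell),\qquad v=\sqrt s\;\Psi_0\Big(\frac ps,\ r-\frac{\ell}{N+1}\Big).
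$$
Then $\Psi$ is an analytic diffeomorphism, symplectic on each leaf, and $H=s^2h_0(I/s)+P\ell+{\rm const}$. We identify $z$ with $w=\Psi(z)$.

Let $\Phi_\theta$, $\theta\in\T^N$, rotate each $v_k$ by the angle $\theta_k$, and let $\p_{\varphi_k}$ be the generators of these rotations. With a suitable orientation,
$$
\phi^tw=\Phi_{t\omega}w,\qquad \omega=\omega(I,\ell)=s\,\nabla h_0(I/s).
$$
For $k\in\Z^N\setminus\{0\}$ the analytic function $k\cdot\omega$ is not identically zero on any leaf. We call a point {\it non-resonant} if $k\cdot\omega\ne0$ there for all such $k$. We write $\lan g\ran=\int g\circ\Phi_\theta\,d\theta$, and call $g$ {\it invariant} if $g=\lan g\ran$.

Let $\mathcal R$ be the reflection $p_i\mapsto-p_{N+1-i}$, $r_i\mapsto r_{N-i}$. It preserves $H$ and $\ell$, and it is symplectic on each leaf.

\begin{lemma}\label{l_refl}
The reflection $\mathcal R$ preserves every action and commutes with all $\Phi_\theta$.
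\end{lemma}

\begin{proof}
Fix a leaf. The function $I_k\circ\mathcal R$ is a first integral. Since non-resonant tori are dense, it is a function of $I$. Its Hamiltonian flow is conjugate to that of $I_k$, hence is $2\pi$-periodic. So its gradient in $I$ is an integer vector, and is constant in the open octant.

The point $v=0$ is the only equilibrium on the leaf, so $\mathcal R$ fixes it. Thus $I\circ\mathcal R=MI$, where $M$ is a matrix of non-negative integers with $M^2=1$. Such a matrix is a permutation. It preserves $H$, and hence the vector $\omega(0,\ell)$. The components of this vector are the frequencies $2s\sin\frac{\pi k}{2N+2}$ of the linearised chain, which are distinct. So $M=1$. Finally, a symplectic map that preserves $I_k$ commutes with the flow of $I_k$.
\end{proof}

\section{Effective equation}\label{s_eff}

In the slow time and in the coordinates $w$, the piston model reads
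$$
dw=\nu^{-1}A(w)\,d\tau+\mathcal P(w)\,d\tau+\sum_\alpha B_\alpha(w)\,d\beta_\alpha,\qquad B_\alpha=\sqrt{2T_\alpha}\,\p_\alpha\Psi,\quad \mathcal P=S\Psi .
$$
Following \cite{K}, we delete the first term and average the rest over the rotations. The {\it effective equation} is
\begin{equation}\label{eff}
\begin{split}
dw={}&\Big(\int_{\T^N}\Phi_{-\theta}\mathcal P(\Phi_\theta w)\,d\theta\Big)d\tau\\
&+\sum_\alpha\int_{\T^N}\Phi_{-\theta}B_\alpha(\Phi_\theta w)\,\beta_\alpha(d\tau,d\theta)
+\sum_k\p_{\varphi_k}\circ d\beta_k .
\end{split}
\end{equation}
Here $\beta_\alpha(d\tau,d\theta)$ are white noises on $\R_+\times\T^N$, the $\beta_k$ are Wiener processes, and all are independent. The last term, written in the Stratonovich form, is absent in \cite{K}. It moves only the angles, and we add it to get ellipticity. The generator of \eqref{eff} is
$$
\EE g=\int_{\T^N}\big(S(g\circ\Phi_{-\theta})\big)\circ\Phi_\theta\,d\theta+\tfrac12\sum_k\p_{\varphi_k}^2g .
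$$
It commutes with the rotations, and
\begin{equation}\label{inv}
\EE g=\lan Sg\ran\quad\text{for invariant } g .
\end{equation}

\begin{proposition}\label{p_well}
Equation \eqref{eff} has a unique global solution for any initial point. The operator $\EE$ has smooth coefficients and is elliptic everywhere.
\end{proposition}

\begin{proof}
The drift is smooth, and the dispersion is a smooth map with values in Hilbert--Schmidt operators. So there is a unique local solution. It is global because $\EE H=\lan SH\ran\le C$.

Let $\xi$ be a covector at $w$ on which the principal symbol of $\EE$ vanishes. Then $\xi$ annihilates all $\p_{\varphi_k}$ and all vectors $\Phi_{-\theta}Y(\Phi_\theta w)$. Since $\phi^t=\Phi_{t\omega}$,
$$
Y_t(w)=\Phi_{-t\omega}Y(\Phi_{t\omega}w)-t\sum_k(Y\omega_k)(\phi^tw)\,\p_{\varphi_k}.
$$
So $\xi$ annihilates every $Y_t(w)$, and $\xi=0$ by Lemma~\ref{l_rank}.
\end{proof}

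\begin{proposition}\label{p_gibbs}
The Gibbs measure $\mathcal G=Z^{-1}e^{-H/\bar T}dz$ is the only probability measure $m$ such that $m(\EE g)=0$ for all $g\in C_c^\infty$.
\end{proposition}

\begin{proof}
By Echeverr\'\i a's theorem (\cite{EK}, Theorem~4.9.17) such a measure is stationary for \eqref{eff}. An elliptic diffusion has at most one stationary probability measure. It remains to check that $\mathcal G$ has the stated property.

Let $S^T_\alpha$ denote the operator $S_\alpha$ with the temperature $T$. If $g$ is invariant, then $g\circ\mathcal R=g$ by Lemma~\ref{l_refl}, so $S_R^Tg=(S_L^Tg)\circ\mathcal R$. By the same lemma,
$$
\lan S^T_Rg\ran=\lan S^T_Lg\ran .
$$
Since $S_\alpha^T$ is affine in $T$, it follows that $\EE g=\lan(S_L^{\bar T}+S_R^{\bar T})g\ran$.

The rotations preserve $H$ and the Lebesgue measure, so they preserve $\mathcal G$. Therefore, for any $g\in C_c^\infty$,
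$$
\mathcal G(\EE g)=\mathcal G(\EE\lan g\ran)=\mathcal G\big((S_L^{\bar T}+S_R^{\bar T})\lan g\ran\big)=0 ,
$$
because each $S_\alpha^{\bar T}$ is symmetric with respect to $\mathcal G$.
\end{proof}

\section{Averaging}\label{s_av}

\subsection{Resonances}

The next lemma replaces the non-degeneracy of the noise. Its first step is a local-time argument, of the kind used for inviscid limits in \cite{Sh}.

\begin{lemma}\label{l_res}
Let $m$ be a finite measure preserved by the flow $\phi^t$. Assume that $|m(Sg)|\le C\sup|g|$ for all invariant $g\in C_c^\infty$. Then $m$-almost every point is non-resonant.
\end{lemma}

\begin{proof}
{\bf Step 1.} {\it If $h\ge0$ is smooth and invariant, then $Y^2h=0$ almost everywhere on $\{h=0\}$.}

Take a smooth compactly supported function $\chi=\chi(H)\ge0$, and put
$$
g_\varepsilon=\chi\,\frac{\varepsilon h}{\varepsilon+h}.
$$
Then $\sup|g_\varepsilon|\to0$ as $\varepsilon\to0$. Since $h\ge0$, we have $|\nabla h|^2\le Ch$ on compact sets. So the functions $Sg_\varepsilon$ are uniformly bounded. They converge pointwise to
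$$
\chi\,\mathbf 1_{\{h=0\}}\sum_\alpha T_\alpha\p_\alpha^2h .
$$
This function is non-negative and has zero integral, which proves the claim.
\smallskip

{\bf Step 2.} {\it For such $h$, the Hessian $d^2h$ vanishes almost everywhere on $\{h=0\}$.}

The restriction of $m$ to $\{h=0\}$ is preserved by the flow. Let $z$ lie in its support. By Step~1, $Y^2h(\phi^tz)=0$ for all $t$. We have $h\circ\phi^t=h$, and $dh=0$ along the orbit. So $d^2h(z)[Y_t,Y_t]=0$. As $d^2h(z)\ge0$, every $Y_t(z)$ lies in its kernel. By Lemma~\ref{l_rank}, $d^2h(z)=0$.
\smallskip

{\bf Step 3.} Taking $h=I_k$ we get $m\{I_k=0\}=0$. So $(I,\ell)$ is a submersion almost everywhere. Now let $f(I,\ell)$ be analytic and take $h=f^2$. We find that the first derivatives of $f$ in $(I,\ell)$ vanish almost everywhere on $\{f=0\}$. These derivatives are again analytic functions of $(I,\ell)$. By induction, all derivatives of $f$ vanish almost everywhere on $\{f=0\}$. So $m\{f=0\}=0$ unless $f\equiv0$. Apply this to $f=k\cdot\omega$.
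\end{proof}

For $g\in C_c^\infty$ set $g_t=t^{-1}\int_0^tg\circ\phi^s\,ds$. Then $g_t\to\lan g\ran$ at non-resonant points as $t\to\infty$, and
\begin{equation}\label{cob}
g-g_t=A\psi_t,\qquad \psi_t=-\frac1t\int_0^t(t-s)\,g\circ\phi^s\,ds\in C_c^\infty .
\end{equation}
Let $z^\nu(\tau)$ be the solution with a fixed initial point, written in the slow time. Its generator is $\nu^{-1}A+S$. Since $SH\le C$,
\begin{equation}\label{tight}
\mathbf P\Big\{\sup_{\tau\le\tau_0}H(z^\nu(\tau))\ge R\Big\}\le C(\tau_0)/R
\end{equation}
uniformly in $\nu$.

\begin{lemma}\label{l_av}
If $g(\tau,z)$ is continuous and compactly supported, then
$$
\E\sup_{\tau\le\tau_0}\Big|\int_0^\tau(g-\lan g\ran)(s,z^\nu(s))\,ds\Big|\to0\quad\text{as}\quad\nu\to0 .
$$
\end{lemma}

\begin{proof}
By approximation we may assume that $g\in C_c^\infty$ does not depend on $\tau$. The measures $m^\nu=\int_0^{\tau_0}{\rm Law}(z^\nu(s))\,ds$ are tight by \eqref{tight}. So it suffices to consider a sequence of $\nu$ along which they converge to some $m$.

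For $\psi\in C_c^\infty$, It\^o's formula gives
\begin{equation}\label{fast}
\E\sup_{\tau\le\tau_0}\Big|\int_0^\tau A\psi(z^\nu(s))\,ds\Big|\le C_\psi\,\nu .
\end{equation}
Hence $m(A\psi)=0$, and the flow preserves $m$. If $\psi$ is invariant, then $A\psi=0$, and It\^o's formula gives $|m(S\psi)|\le2\sup|\psi|$. So Lemma~\ref{l_res} applies.

By \eqref{cob} and \eqref{fast}, the upper limit of the quantity in the lemma is at most $m(|g_t-\lan g\ran|)$, for any $t$. This tends to zero as $t\to\infty$.
\end{proof}

\subsection{Proof of Theorem B}

In \cite{K} the limiting trajectories of the actions are lifted to solutions of the effective equation. Here it is simpler to lift test functions and measures.
\smallskip

{\bf i)} The drift and dispersion of $(I,\ell)(z^\nu)$ are bounded on sublevel sets of $H$, uniformly in $\nu$. By \eqref{tight}, the laws of these processes are tight.

Let $\mathcal T_\tau$ be the Markov semigroup of \eqref{eff}. Take an invariant $f\in C_c^\infty$ and times $\tau_1<\tau_2$, and put $u(s)=\mathcal T_{\tau_2-s}f$. By Proposition~\ref{p_well} and parabolic regularity, $u$ is bounded and smooth for $s\le\tau_2$. It is invariant, since $\EE$ commutes with the rotations. So $Au=0$, and $\p_su=-\lan Su\ran$ by \eqref{inv}. The drift of $u(s,z^\nu(s))$ therefore equals $Su-\lan Su\ran$.

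Stop the process when $H$ reaches $R$, and apply Lemma~\ref{l_av} to $Su$, cut off by a function of $H$. Using \eqref{tight}, and letting $\nu\to0$ and then $R\to\infty$, we get
$$
\E\,\Big|\E\big(f(z^\nu(\tau_2))\mid\mathcal F_{\tau_1}\big)-\mathcal T_{\tau_2-\tau_1}f(z^\nu(\tau_1))\Big|\to0 ,
$$
where $\mathcal F_\tau$ is the natural filtration. By tightness this extends to all bounded continuous invariant $f$. Iterating, we see that the finite-dimensional distributions of $(I,\ell)(z^\nu)$ converge to those of $(I,\ell)(w)$.
\smallskip

{\bf ii)} By Theorem~A the measures $\mu_{N,\nu}$, $\nu\le1$, are tight. Let $m$ be a limit point as $\nu\to0$. From \eqref{stat} we get $m(Ag)=0$ for all $g\in C_c^\infty$, and $m(Sg)=0$ for invariant $g\in C_c^\infty$. By Lemma~\ref{l_res},
$$
m(g)=m(g_t)\to m(\lan g\ran)\quad\text{as}\quad t\to\infty,
$$
so $m$ is preserved by the rotations. Then, by \eqref{inv},
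$$
m(\EE g)=m(\EE\lan g\ran)=m(S\lan g\ran)=0
$$
for all $g\in C_c^\infty$. By Proposition~\ref{p_gibbs}, $m=\mathcal G$. \qed

\section{Heat flux in long chains}\label{s_flux}

We return to both models. In this section no constant depends on $N$. We write $\Delta=T_L-T_R$.

\subsection{An exact relation}

Apply \eqref{stat} to the linear functions. In the piston model the functions $p_i$ show that all $\mu(F_i)$ are equal, and $\ell$ shows that their value is $P$. In the Langevin model the functions $r_i$ and $\sum p_i$ show that all $\mu(p_i)=0$, and then the $p_i$ give the same conclusion. Thus
$$
\mu(F_i)=P\qquad\text{for all } i .
$$
We have $S_LH=T_LF_0-(F_0-P)^2$ in the piston model, and $S_LH=T_L-p_1^2$ in the Langevin model. Put $\varkappa=1$ in the first case and $\varkappa=P$ in the second. Then the definition of $J$ reads
\begin{equation}\label{jj}
\mu(j_0)=P^2+PT_L-\varkappa J/\nu,\qquad \mu(j_N)=P^2+PT_R+\varkappa J/\nu .
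\end{equation}
Since $j_0,j_N\ge0$, both means are bounded by a constant. By \eqref{hom} and \eqref{stat},
\begin{equation}\label{exact}
P\Delta-2\varkappa J/\nu=-\nu\,\mu(SQ).
\end{equation}

The right-hand side is controlled by the entropy production, as in \cite{EPR2,BO}.

\begin{lemma}\label{l_ent}
We have $J\Delta\ge0$. For any $g$ as in \eqref{stat},
$$
|\mu(Sg)|^2\le\frac{J\Delta}{\nu T_R}\sum_\alpha\mu\big((\p_\alpha g)^2\big).
$$
\end{lemma}

The lemma is proved in Appendix~\ref{a_ent}. It remains to bound the boundary derivatives of $Q$.

\begin{proposition}\label{p_mom}
The quantity $X_Q=\sum_\alpha\mu\big((\p_\alpha Q)^2\big)$ is at most $C(1+\nu^2)$ in the piston model, and at most $C(\nu)$ in the Langevin model.
\end{proposition}

\begin{proof}[Proof of Theorem C]
If $\Delta=0$, then $J=0$ by \eqref{exact} and Lemma~\ref{l_ent}. Otherwise put $y=J/(\nu\Delta)\ge0$. The same two statements give
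$$
|P-2\varkappa y|\le\nu\,(X_Q\,y/T_R)^{1/2}.
$$
By Proposition~\ref{p_mom}, $y$ is bounded away from $0$ and from $\infty$, uniformly in $N$. In the piston model with $\nu\le1$ the inequality gives first $y\le C$, and then $|y-P/2|\le C\nu$.
\end{proof}

\subsection{Proof of Proposition \ref{p_mom}}

All means below are finite by Theorem~A.
\smallskip

{\bf a)} {\it Piston model.} Here $\p_LQ=-p_1F_0$ and $\p_RQ=-p_NF_N$, and $\mu(F_0^2+F_N^2)\le C$ by \eqref{jj}. Put
$$
m_L=\mu\big(F_0(p_1^2+F_1)\big),\qquad m_R=\mu\big(F_N(p_N^2+F_{N-1})\big).
$$
We have $S_LF_0=F_0(T_L+P-F_0)$. So \eqref{stat} with $g=p_1F_0$ and \eqref{bal} give
$$
m_L=\mu(F_0^2)+\nu\,\mu\big(p_1F_0\,(T_L+P-F_0)\big)\le C\big(1+\nu X_Q^{1/2}\big).
$$
The same bound holds for $m_R$.

The terms of $Q_4$ that contain $F_0$ are $F_0(p_1^2+F_1)+F_0^2$. Hence
$$
S_LQ_4=F_0(p_1^2+F_1)(T_L+P-F_0)+2F_0^2(2T_L+P-F_0),
$$
and symmetrically for $S_RQ_4$. Since $AQ_4=0$, we have $\mu(SQ_4)=0$. The terms of highest degree are all negative, and they include $-p_1^2F_0^2-p_N^2F_N^2$. Therefore
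$$
X_Q\le C(1+m_L+m_R)\le C\big(1+\nu X_Q^{1/2}\big),
$$
which implies $X_Q\le C(1+\nu^2)$.
\smallskip

{\bf b)} {\it Langevin model.} Now constants may depend on $\nu$. We have $\p_LQ=p_1^2+P+F_1$, and $\mu(p_1^2+p_N^2)=T_L+T_R$. Put
$$
X=\mu\big(p_1^4+p_N^4+F_1p_1^2+F_{N-1}p_N^2\big).
$$
By \eqref{stat} with $g=d_i$, $2\le i\le N-1$, the means $\mu(j_1),\dots,\mu(j_{N-1})$ have a common value $j$. With $g=p_2F_1$ and $g=p_{N-1}F_{N-1}$, relations \eqref{bal} give
\begin{equation}\label{second}
\mu(F_1p_2^2)\le j,\qquad \mu(F_{N-1}p_{N-1}^2)\le j .
\end{equation}
With $g=d_1$ we get
\begin{equation}\label{jbound}
j=\mu(j_0)+\nu\,\mu\big(2T_Lp_1-p_1^3-p_1(P+F_1)\big)\le C(1+X^{3/4}),
\end{equation}
where we used that $\mu(|p_1|F_1)\le(PX)^{1/2}$.

Let $u_\alpha=\p_\alpha Q_4$. Then $u_L=p_1^3+F_1(2p_1+p_2)$ and
$$
S_LQ_4=T_L(3p_1^2+2F_1)-p_1u_L,\qquad p_1u_L\ge p_1^4+F_1p_1^2-\tfrac14F_1p_2^2 ,
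$$
and symmetrically at the right end. Also $AQ_4=P(u_L-u_R)$. So \eqref{stat} with $g=Q_4$ and \eqref{second} imply
$$
X\le\tfrac12j+C+C\mu(|u_L|+|u_R|).
$$
By H\"older's inequality and \eqref{second},
$$
\mu(|u_\alpha|)\le X^{3/4}+2(PX)^{1/2}+(Pj)^{1/2}.
$$
Together with \eqref{jbound} this gives $X\le C(1+X^{3/4})$. Hence $X$ and $j$ are bounded. Finally,
$$
\mu(F_1^2)=j-\mu(F_1p_1p_2)\le j+(Xj)^{1/2},
$$
and likewise for $F_{N-1}$. So $X_Q\le C$. \qed

\section{Appendices}

\subsection{Lyapunov function}\label{a_lyap}

We prove Proposition~\ref{p_lyap} by adding correctors to $H^2$, in the spirit of \cite{HM}. All constants are uniform in $\nu\le\nu_0$. Put
$$
K=1+\tfrac12\sum_{i=1}^Np_i^2+\sum_{i=0}^NF_i,\qquad D=\sum_\alpha(\p_\alpha H)^2,
$$
$$
E=\sum_{i=0}^NF_i^2+\sum_{i=1}^N(F_{i-1}+F_i)p_i^2,\qquad \DD=1+D+EK^{-1/2}.
$$
The difference $H-K-P\ell$ is constant. In both models
\begin{equation}\label{elem}
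\begin{gathered}
K+\sum|r_i|\le CH,\qquad |AK|\le C\sqrt D,\qquad j_0\le C(1+D),\\
F_0+F_N\le C(1+\sqrt D),\qquad F_0+F_N+D\ge c_0(1+D),\\
SH\le C_0(F_0+F_N)-D .
\end{gathered}
\end{equation}
Let $y_i=\sum_{k\in\Lambda,\,k<i}r_k-\ell/2$. Then $|y_i|\le CH$ and $Ay_i=p_i-\bar p$, where $\bar p=\frac12(p_0+p_{N+1})$ satisfies $|\bar p|\le\sqrt D$.
\smallskip

{\bf Step 1.} {\it A corrector for large $K$.}

By \eqref{bal}, each of the functions $j_i$, $F_i(p_i^2+F_{i-1})$ and $F_{i-1}(p_i^2+F_i)$ differs from $j_0$ by $A$ applied to a linear combination of the monomials $p_k^3$, $p_kF_k$, $p_kF_{k-1}$. Moreover,
$$
E\le\sum_{i=0}^Nj_i+\tfrac32\sum_{i=1}^N(F_{i-1}+F_i)p_i^2 .
$$
So some linear combination $G_1$ of these monomials satisfies
$$
AG_1\le C(1+D)-E,\qquad |G_1|\le CK^{3/2}.
$$
For $G_2=-\sum y_ip_i^3$ we have $|G_2|\le CHK^{3/2}$ and
$$
AG_2\le-\sum p_i^4+C\sqrt D\,K^{3/2}+C_1HE .
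$$
Set
$$
W=K^{-1/2}\big((C_1+2)HG_1+G_2\big).
$$
Then $|W|\le CHK$. Since $E+\sum p_i^4\ge cK^2-C$, relations \eqref{elem} give
\begin{equation}\label{AW}
AW\le CH(1+D)-cK^{3/2}-HEK^{-1/2}.
\end{equation}

We claim that
\begin{equation}\label{dW}
|\p_\alpha W|\le CH\DD^{1/2},\qquad |\p_\alpha^2W|\le CH(1+\sqrt D).
\end{equation}
By symmetry take $\alpha=L$. In the piston model, the first two derivatives of $K$, $H$, $G_1$, $G_2$ are bounded by $CF_0$, $C(1+F_0)$, $CF_0\sqrt K$, $CK^{3/2}$ respectively. As $F_0\le K$, both derivatives of $W$ are at most $CH(1+F_0)$.

In the Langevin model $\p_LK=\p_LH=p_1$, and
$$
|\p_LG_1|\le C(1+p_1^2+F_1),\qquad |\p_LG_2|\le CHp_1^2,
$$
$$
|\p_L^2G_1|\le C|p_1|,\qquad |\p_L^2G_2|\le CH|p_1| .
$$
So $|\p_LW|\le CH(1+|p_1|+F_1K^{-1/2})$ and $|\p_L^2W|\le CH$. Since $F_1^2\le E$, the claim follows.

By \eqref{dW} and Young's inequality, $\nu|SW|\le\frac12HEK^{-1/2}+CH(1+D)$. With \eqref{AW} this gives
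\begin{equation}\label{LW}
\LL W\le CH(1+D)-cK^{3/2}-\tfrac12HEK^{-1/2}.
\end{equation}

{\bf Step 2.} {\it A corrector for large $\ell$.}

Let $G=\sum y_ip_i$, so that $|G|\le CH^{3/2}$. Summation by parts gives
$$
AG=\sum_{i=1}^Np_i(p_i-\bar p)+\sum_{i\in\Lambda}r_iF_i-\tfrac12\ell\,(F_0+F_N),
$$
and $r_iF_i\le1$. In the piston model $|SG|\le C\sqrt K(1+\sqrt D)$, and we put $G_3=G$. In the Langevin model $SG=\frac12\ell(p_1-p_N)=-A(\ell^2/4)$, and we put $G_3=G+\nu\ell^2/4$, so that $\LL G_3=AG$. Expressing $P\ell$ through $H-K$, in both cases we get
\begin{equation}\label{LG}
\LL G_3\le CK(1+\sqrt D)-\frac{H}{2P}(F_0+F_N),\qquad |\p_\alpha G_3|\le CH .
\end{equation}

{\bf Step 3.} {\it Conclusion.}

Set
$$
\VV=\tfrac12H^2+\nu\varepsilon W+2P(C_0+1)\,\nu\,G_3+C_2 .
$$
If $\varepsilon$ is small and $C_2$ is large, then $\VV\ge1$ and $cH^2\le\VV\le CH^2$. By \eqref{elem}, \eqref{LW} and \eqref{LG},
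\begin{equation*}
\begin{split}
\nu^{-1}\LL\VV\le{}&-(c_0-C\varepsilon)H(1+D)-c\varepsilon K^{3/2}-\tfrac12\varepsilon HEK^{-1/2}\\
&+CD+CK(1+\sqrt D).
\end{split}
\end{equation*}
Fix $\varepsilon$ so that $C\varepsilon\le c_0/4$. We have $CK\sqrt D\le\frac14c_0HD+C'K$, and any multiple of $K$ is bounded by $c\varepsilon K^{3/2}$ plus a constant. Also $CD\le\frac14c_0HD+C$, since $D$ is bounded on sublevel sets of $H$. Therefore
$$
\LL\VV\le\nu(C-cH\DD),\qquad (\p_\alpha\VV)^2\le CH^2\DD\le C\VV\DD .
$$
It follows that
$$
\LL\VV^n\le n\nu\,\VV^{n-1}\big(C-cH\DD+C_n\DD\big).
$$
For large $H$ the right-hand side is at most $-\nu c_nH^{2n-1}$. On sublevel sets of $H$ it is at most $C\nu$. So we may take $\VV_n=\VV^n$. \qed

\subsection{Entropy production}\label{a_ent}

We prove Lemma~\ref{l_ent}. The smooth density $\rho$ of $\mu$ satisfies
$$
A\rho=\nu\sum_\alpha\p_\alpha\big(T_\alpha\p_\alpha\rho+\rho\,\p_\alpha H\big).
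$$
Let $\chi_R=\chi(H/R)$, where $\chi$ is a non-increasing smooth cut-off equal to $1$ near zero. For $0<\delta<1$ define functions $\vartheta,\Theta,\Xi$ on $[0,\infty)$, vanishing at zero, by
$$
\vartheta'(s)=s^{-1}\mathbf 1_{[\delta,1/\delta]}(s),\qquad \Theta'=\vartheta,\qquad \Xi'(s)=s\,\vartheta'(s).
$$
Then $\vartheta\le C_\delta$, $\Theta(s)\le C_\delta s$, and $\Xi(s)\uparrow s$ as $\delta\to0$.

Multiply the equation by $\chi_R\vartheta(\rho)$ and integrate. The left-hand side gives zero, because $A$ is divergence-free and $A\chi_R=0$. Integrating by parts, we obtain
\begin{equation*}
\begin{split}
\sum_\alpha T_\alpha\int\chi_R\,\vartheta'(\rho)(\p_\alpha\rho)^2
=\sum_\alpha\int\Big(&\Xi(\rho)\,\p_\alpha(\chi_R\p_\alpha H)+T_\alpha\Theta(\rho)\,\p_\alpha^2\chi_R\\
&-\rho\,\vartheta(\rho)\,\p_\alpha\chi_R\,\p_\alpha H\Big).
\end{split}
\end{equation*}
By Theorem~A the terms with derivatives of $\chi_R$ vanish as $R\to\infty$. Letting then $\delta\to0$, we get
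$$
\sum_\alpha T_\alpha\int_{\{\rho>0\}}\frac{(\p_\alpha\rho)^2}{\rho}=\sum_\alpha\mu(\p_\alpha^2H)<\infty .
$$
Put $\mathcal I_\alpha=\int_{\{\rho>0\}}\rho^{-1}(T_\alpha\p_\alpha\rho+\rho\,\p_\alpha H)^2$. Expanding the square and using the last identity, we find
$$
\sum_\alpha\frac{\mathcal I_\alpha}{T_\alpha}=-\sum_\alpha\frac{\mu(S_\alpha H)}{T_\alpha}=\frac{J\Delta}{\nu T_LT_R}.
$$
Hence $J\Delta\ge0$ and $\mathcal I_L+\mathcal I_R\le J\Delta/(\nu T_R)$. Finally,
$$
\mu(S_\alpha g)=-\int\p_\alpha g\,\big(T_\alpha\p_\alpha\rho+\rho\,\p_\alpha H\big),
$$
and $\p_\alpha\rho=0$ where $\rho=0$. The lemma follows from the Cauchy--Schwarz inequality. \qed

\end{document}
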